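\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Po{\operatorname{Po}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\diag{\operatorname{diag}}
\newcommand\WP{\mathrm{WP}}
\newcommand\bU{\mathbf U}
\newcommand\bK{\mathbf K}
\newcommand\bS{\mathbf S}
\newcommand\bG{\mathbf G}
\newcommand\bv{\mathbf v}
\newcommand\bc{\mathbf c}
\newcommand\cU{\mathcal U}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\sQ{\mathsf Q}
\newcommand\sk{\mathsf k}
\newcommand\gl{\lambda}
\newcommand\eps{\varepsilon}
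\newcommand\ind{\mathbf 1}
\newcommand\dl{d\log}
\newcommand\pto{\overset{\mathrm p}{\longrightarrow}}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}

\title[Unicellular maps and hyperbolic surfaces]{Contiguity of unicellular maps and hyperbolic surfaces in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cut locus of a point in a closed hyperbolic surface is generically a cubic map with one face. We prove that for a uniform point in a Weil--Petersson random surface, this map is contiguous to a uniform cubic unicellular map as the genus tends to infinity. The density of one law with respect to the other is asymptotically an explicit function of the numbers of short cycles. This establishes a form of the conjecture of Janson and Louf that the two models are the same in high genus. We also show that a typical cell of Penner's decomposition of moduli space has the average Weil--Petersson volume up to a bounded factor, and that the cut locus is contiguous to a random loopless cubic graph.
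\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Unicellular maps.}
Pairing the sides of a polygon produces an oriented surface with a graph drawn on it, called a unicellular map. Among random maps of growing genus, the unicellular ones are the best understood, largely because of the bijection of Chapuy, F\'eray and Fusy \cite{CFF}. There are results on their local limit \cite{ACCR}, their diameter \cite{Ray}, their short cycles \cite{JL1,JL2} and their kernel \cite{CKM}. For triangulations, see \cite{BL,BCL,Lions}.

\subsection*{Hyperbolic surfaces.}
The continuous counterpart is a closed hyperbolic surface $\bS_g$ of genus $g$ drawn from the Weil--Petersson measure \cite{Mir13}. Janson and Louf \cite{JL2} found that the rescaled cycle lengths of a sparse unicellular map have the same Poisson limit as the lengths of the closed geodesics of $\bS_g$ \cite{MP}; see also \cite{BGL}. They conjectured that the two models are asymptotically the same. One should obtain $\bS_g$ by gluing a hyperbolic polygon along a random unicellular map, and thereby carry properties of maps over to surfaces. They proposed a formulation with the Gromov--Hausdorff distance, and pointed out that it might have to be adjusted. Earlier, Mirzakhani \cite{Mir13} had noted that it is unclear how the Weil--Petersson measure is related to the model of Brooks and Makover \cite{BM}, which is built from random cubic maps. To our knowledge, the evidence so far has consisted of particular statistics that agree.

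\subsection*{Contiguity.}
In this paper we compare the laws themselves. Let $\cU_g$ be the set of rooted cubic unicellular maps of genus $g$, and let $\bU_g$ be a uniform element of $\cU_g$. Choose a point of $\bS_g$ according to area. The sides of its Dirichlet polygon project to its cut locus, which is almost surely a cubic unicellular map. Rooting it uniformly gives a random element $\bK_g$ of $\cU_g$.

Let $X_k(G)$ be the number of cycles of length $k$ in $G$, and put
\begin{equation}\label{WK}
\nu_k:=\frac{2^k-2}{2k},\qquad
W_K(G):=\prod_{k=2}^K\tau_k^{X_k(G)}e^{-\nu_k(\tau_k-1)} .
\end{equation}
Here $\tau_k\in(0,\infty)$ is an explicit $2k$-fold integral, defined in \eqref{tau}. We will see that $\sum_k\nu_k(\tau_k-1)^2<\infty$.

\begin{theorem}\label{T1}
The sequences $\bK_g$ and $\bU_g$ are contiguous: for any sets $\mathcal E_g\subseteq\cU_g$,
\[
\P(\bK_g\in\mathcal E_g)\to0\iff\P(\bU_g\in\mathcal E_g)\to0 .
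\]
More precisely,
\begin{equation}\label{t1}
\lim_{K\to\infty}\limsup_{g\to\infty}\sum_{G\in\cU_g}
\bigl|\P(\bK_g=G)-W_K(G)\,\P(\bU_g=G)\bigr|=0 .
\end{equation}
\end{theorem}

Conditioning on the cut locus gives at once a statement about surfaces.

\begin{corollary}\label{C1}
Choose $G\in\cU_g$ at random. Then glue along $G$ a hyperbolic polygon, drawn from the Weil--Petersson measure on Dirichlet polygons with this side pairing. If $G$ is uniform, the resulting surface is contiguous to $\bS_g$. If $G$ has probability proportional to $W_K(G)$, where $K\to\infty$ slowly enough, then the surface can be coupled with $\bS_g$ so that the two are isometric with probability tending to $1$.
\end{corollary}

\begin{remark}
This is not literally the statement proposed in \cite{JL2}, which also keeps the edge lengths of the map. Those lengths cannot be realized. A uniform unicellular map with $m\gg g^3$ edges has a kernel asymptotically distributed as $\bU_g$, and its $2$-core has $(1+o(1))\sqrt{3mg}$ edges \cite{CKM}. With the scaling $\sqrt{12g/m}$ of \cite{JL2}, the polygon would have perimeter $(12+o(1))g$. But a hyperbolic polygon of area $4\pi(g-1)$ has perimeter larger than $4\pi(g-1)$. Corollary~\ref{C1} keeps the kernel and resamples the lengths.
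\end{remark}

\subsection*{Volumes of cells.}
The moduli space of surfaces with one cusp has a cell decomposition whose top-dimensional cells are indexed by the cubic unicellular maps \cite{Pen87}. Let $\vol(G)$ be the Weil--Petersson volume of the cell of $G$ in Teichm\"uller space. Penner \cite{Pen92} and Grushevsky \cite{Gru} gave lower and upper bounds for these volumes, which differ by a factor exponential in $g$. By \cite{MZ,WL}, the average $\E\vol(\bU_g)$ has order $\sqrt g\,(2\pi^2/3)^{2g}$. Theorem~\ref{T1} will be deduced from the following result.

\begin{theorem}\label{T2}
We have
\begin{equation}\label{t2}
\lim_{K\to\infty}\limsup_{g\to\infty}
\E\Bigl|\frac{\vol(\bU_g)}{\E\vol(\bU_g)}-W_K(\bU_g)\Bigr|=0 .
\end{equation}
In particular, with independent $X_k\sim\Po(\nu_k)$,
\[
\frac{\vol(\bU_g)}{\E\vol(\bU_g)}\dto W:=\prod_{k\ge2}\tau_k^{X_k}e^{-\nu_k(\tau_k-1)},
\]
where $W>0$ almost surely and $\E W=1$.
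\end{theorem}

\subsection*{Cubic graphs.}
Along the way we identify the underlying graphs. Let $n:=4g-2$, and let $\bG_n$ be the cubic configuration model on $n$ vertices.

\begin{theorem}\label{T3}
The underlying graph of $\bU_g$, and hence that of $\bK_g$, is contiguous to $\bG_n$ conditioned to have no loop.
\end{theorem}

Thus the theory of random regular graphs applies to the cut locus of a random hyperbolic surface. For instance, $\bK_g$ is simple with probability tending to $e^{-\tau_2/2}$. Given this, with high probability it is Hamiltonian \cite{RW}, its second eigenvalue is $2\sqrt2+o(1)$ \cite{Fri}, and its graph diameter is $\log_2g+\log_2\log g+O(1)$ \cite{BF}.

\subsection*{Structure of the paper.}
Section~\ref{Sdef} contains the definitions and the geometric results that we quote. There, $\vol(G)$ appears as the partition function of a spin system on the graph $G$, with continuous spins and hard constraints. Section~\ref{Sgraph} compares $\bU_g$ with $\bG_n$. In Section~\ref{Stree} we solve the spin system on the cubic tree, and show that distant spins carry no information about the root. Section~\ref{Spoly} shows that this solution is the local limit of the Weil--Petersson surface. In Section~\ref{Scol} we rewrite the system exactly with finitely many colours, and prove Theorem~\ref{T2}. Section~\ref{Sclosed} treats closed surfaces.

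The scheme of Section~\ref{Scol} is small subgraph conditioning \cite{RW,Jan}. The idea of truncating the second moment by the overlap of two samples is taken from the theory of random factor graphs \cite{CEJKK}. The cut locus of a cusp has been used to study Weil--Petersson surfaces of genus $0$ in \cite{BC}.

\subsection*{Index of notations}
\begin{itemize}
\item $g$, $n=4g-2$: the genus and the number of vertices;
\item $\bU_g$, $\bG_n$: the uniform unicellular map and the configuration model;
\item $\bS_g^*$, $\bK_g^*$: the random surface with one cusp, and the cut locus of the cusp;
\item $H$, $|H|$, $r(H)$: a piece, its number of vertices and its cyclomatic number;
\item $\gl$, $\Omega$: the $\gl$-lengths and the total length of the horocycle;
\item $\alpha_h$, $t_h$, $s_h$, $D$: an angle, two arcs and the circumdiameter of a triangle;
\item $w_H$, $\mu$: the measure \eqref{wH} on a piece, and the law on the infinite tree;
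\item $\xi$, $\cA$, $*$: a colouring, the proper colours and the blank colour;
\item $B$, $\Lambda(B)$, $\bv(B)$: a block, its intensity and its vector of counts;
\item $Z_N$, $Z_{N,\tilde N}$: partition functions with prescribed numbers of colours.
\end{itemize}

\section{Definitions}\label{Sdef}

Graphs may have loops and multiple edges, and an edge is a pair $\{h,\bar h\}$ of half-edges. A \emph{piece} $H$ is a finite connected graph with three half-edges at each vertex, some of which, the \emph{legs}, may be unpaired. If $H$ has $|H|$ vertices and cyclomatic number $r(H)$, it has $|H|+2-2r(H)$ legs. A \emph{tree} is a piece with $r(H)=0$. The piece $C_k$ is the cycle of length $k$ with a leg at each vertex. Automorphisms act on half-edges.

A \emph{cubic map} is a piece without legs, with a cyclic order at each vertex. It is \emph{unicellular} if it has one face, and then it has no loop. Maps are rooted at a half-edge. The graph $\bG_n$ is obtained by pairing uniformly the $3n$ half-edges of $n$ labelled vertices.

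\subsection{Surfaces with a cusp}
We follow Penner \cite{Pen87}. Consider a hyperbolic surface with one cusp and a horocycle around it, of length $\Omega$. A geodesic arc from the cusp to itself has \emph{$\gl$-length} $e^{d/2}$, where $d$ is the signed distance between the horocycles at the two ends of a lift. In an ideal triangle with $\gl$-lengths $a,b,c$, the corner opposite to $a$ has horocyclic length $a/(bc)$. In any ideal triangulation these numbers add up to $\Omega$, so every simple arc has $\gl\ge1/\Omega$. Moving the horocycle multiplies all $\gl$-lengths by a factor $\zeta$ and divides $\Omega$ by $\zeta$.

The sides of the triangles correspond to the half-edges of the dual map. If $h$ is the side $a$ above, let $\kappa_h:=(b^2+c^2-a^2)/(2bc)$. An arc is \emph{Delaunay} if
\begin{equation}\label{del}
\kappa_h+\kappa_{\bar h}>0 .
\end{equation}
When $a,b,c$ are the sides of a Euclidean triangle, $\kappa_h=\cos\alpha_h$, where $\alpha_h$ is the angle opposite to $h$, and $\gl_h=D\sin\alpha_h$, where $D$ is the circumdiameter. Then \eqref{del} says that the \emph{gap} $\pi-\alpha_h-\alpha_{\bar h}$ is positive. We call positive numbers $\gl$ on the edges and legs of a piece \emph{Delaunay} if they satisfy the triangle inequalities at every vertex and \eqref{del} on every edge.

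Let $V_{g,m}(\ell)$ be the Weil--Petersson volume of the moduli space of surfaces of genus $g$ with $m$ geodesic boundaries of lengths $\ell$, and let $V_{g,m}:=V_{g,m}(0)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] \cite{Pen87,Pen92} Almost every surface with one cusp has a unique ideal triangulation whose arcs are all Delaunay. Its dual is the cut locus of the cusp. The cell of $G$ is the cone of Delaunay vectors $\gl$ on $G$, modulo scaling. The Weil--Petersson measure is $\prod_e\dl\gl_e$ modulo scaling, times a constant depending only on $g$.

\item[(F2)] Let $z_e$ be the shear coordinates of an ideal triangulation that spirals around the boundaries of a surface of Euler characteristic $\chi$. Then $d\WP\prod_id\ell_i=2^{|\chi|}\prod_edz_e$, and a cusp corresponds to $\ell_i=0$. Indeed, the Weil--Petersson bracket is constant in these coordinates and equals that of Kontsevich \cite{Fock,Mon}, and the power of $2$ is computed in \cite[Appendix~C]{Kon}.

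\item[(F3)] \cite{MZ} There is a constant $C$ such that, for fixed $m$,
\[
V_{g,m}\sim Cg^{-1/2}(2g-3+m)!\,(4\pi^2)^{2g-3+m}.
\]
Moreover \cite{MP,NWX},
\[
1-O\Bigl(\frac{\sum_i\ell_i^2}{g}\Bigr)\le\frac{V_{g,m}(\ell)}{V_{g,m}}\prod_i\frac{\ell_i}{2\sinh(\ell_i/2)}\le1 .
\]
\end{enumerate}

Let $\bS_g^*$ be the Weil--Petersson random surface with one cusp, with the horocycle of length
\begin{equation}\label{Omega}
\Omega=\pi^2n,
\end{equation}
and let $\bK_g^*$ be the cut locus of its cusp, uniformly rooted. Thus $\P(\bK^*_g=G)$ is proportional to $\vol(G)$. Since $\kappa_h$ is symmetric in $b$ and $c$, (F1) shows that \emph{$\vol(G)$ depends only on the underlying graph of $G$}.

\subsection{Further notation}
Limits are taken as $g\to\infty$ unless stated otherwise, and whp means with probability tending to $1$. The value of a constant $C$ may change from line to line. A \emph{local function} is a measurable function of the variables within a fixed distance of a given half-edge.

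\section{One-face embeddings of cubic graphs}\label{Sgraph}

Let $\nu_k^0:=2^k/(2k)$. The variables $X_k(\bG_n)$ converge jointly to independent $\Po(\nu^0_k)$ variables. For a sequence $a=(a_k)_{k\ge1}$ of nonnegative numbers, put $W_K^0[a]:=\prod_{k=1}^Ka_k^{X_k}e^{-\nu_k^0(a_k-1)}$. We use small subgraph conditioning in the following form; see \cite[Theorem~1]{Jan}.

\begin{lemma}\label{LSSC}
Let $L\ge0$ be a function of $\bG_n$ with $\E L\to1$. Suppose that, under the law biased by $L$, the $X_k$ converge jointly to independent $\Po(\nu_k^0a_k)$ variables, and that
\[
\limsup\E L^2\le\exp\sum_k\nu_k^0(a_k-1)^2<\infty .
\]
Then $\lim_K\limsup_n\E(L-W^0_K[a])^2=0$.
\end{lemma}

\begin{proof}
The probability that $\bG_n$ has $j$ disjoint $k$-cycles is at most $C_k^j/j!$. Since the degrees are bounded, all exponential moments of $X_k$ are therefore bounded. Let $s_K:=\exp\sum_{k\le K}\nu_k^0(a_k-1)^2$. Then $\E W_K^0[a]^2\to s_K$, and $\liminf\E(LW^0_K[a])\ge s_K$ by Fatou's lemma. Now expand the square.
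\end{proof}

For independent $X_k\sim\Po(\nu_k^0)$, the products $W_K^0[a]$ form a martingale bounded in $L^2$. Its limit is almost surely positive, except when $X_k>0$ for some $k$ with $a_k=0$ \cite[Theorem~1]{Jan}. The same applies to $W$ in Theorem~\ref{T2}.

Let $U(G)$ be the number of the $2^n$ choices of cyclic orders on $G$ that give one face, and let $\bar U:=U(\bG_n)/\E U(\bG_n)$. Biasing $\bG_n$ by $\bar U$ gives the underlying graph of $\bU_g$.

\begin{proposition}\label{PU}
Lemma~\ref{LSSC} applies to $\bar U$ with $a_k=1-2^{1-k}$. In particular, $\bar U^2$ is uniformly integrable, and Theorem~\ref{T3} holds for $\bU_g$.
\end{proposition}

\begin{proof}
By Petri \cite[Theorem~B]{Petri}, the $X_k(\bU_g)$ converge to independent $\Po(\nu_k)$ variables, and $\nu_k=\nu_k^0a_k$. We have $\exp\sum_k\nu_k^0(a_k-1)^2=4$. It remains to show that $\E\bar U^2=\E U(\bU_g)/\E U(\bG_n)\to4$.

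By \cite{WL}, $|\cU_g|=2(6g-3)!/(12^gg!\,(3g-2)!)$. Hence Stirling's formula gives
\[
2^{-n}\E U(\bG_n)=\frac{3^{n-1}(n-1)!\,|\cU_g|}{(3n-1)!!}\sim\frac1{6g}.
\]
By \cite[Theorem~5]{CFF}, the graph of $\bU_g$ is distributed as a random tree with $3g$ leaves and all other vertices of degree $3$, whose leaves are merged into uniformly chosen triples. Choose the cyclic orders at random. Those at the inner vertices of the tree arrange the leaves in a $3g$-cycle $c$. Those at the merged vertices form a uniform permutation $\sigma$ with $g$ cycles of length $3$. The faces are the cycles of $c\sigma$. Only the hook characters $\chi_j$ are nonzero on a $3g$-cycle, so Frobenius' formula gives
\[
2^{-n}\E U(\bU_g)=\frac1{3g}\sum_{j=0}^{3g-1}\chi_j(\sigma)\binom{3g-1}j^{-1},
\qquad\sum_j\chi_j(\sigma)y^j=\frac{(1+y^3)^g}{1+y}.
\]
Thus $|\chi_j(\sigma)|=\binom{g-1}{\lfloor j/3\rfloor}$. The first and last terms of the sum equal $1$, and the others contribute $o(1)$. So $2^{-n}\E U(\bU_g)\sim2/(3g)$, as required. Finally, $a_k$ vanishes only for $k=1$, which gives the contiguity.
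\end{proof}

\section{Triangles in trees}\label{Stree}

\subsection{The law on the tree}
For $\kappa>-1$ let $\Phi(\kappa):=\int_0^\infty(1+2\kappa x+x^2)^{-1}dx$, and let $\Phi(\kappa):=\infty$ otherwise. For a side $h$ of an ideal triangle, put
\[
t_h:=\gl_h\Phi(\kappa_h),\qquad s_h:=\gl_h\Phi(-\kappa_h).
\]
If $t_h<\infty$, then \eqref{del} reads $s_{\bar h}>t_h$. In a Euclidean triangle, $t_h=D\alpha_h$ and $s_h=D(\pi-\alpha_h)$ are the two arcs of the circumcircle cut by $h$.

\begin{lemma}\label{Llens}
Consider a triangle with sides $0,1,2$, and fix $\gl_0$. The map $(\gl_1,\gl_2)\mapsto s_0$ sends the measure $(2/\gl_0)\,d\gl_1d\gl_2$ on $\{s_0<\infty\}$ to Lebesgue measure on $(0,\infty)$. On this set, $s_0=t_1+t_2$ and $\gl_1,\gl_2\le\max(\gl_0,s_0)$.
\end{lemma}

\begin{proof}
The inequality $s_0\le\gl_0\Phi(\kappa)$ means $\gl_1^2+2\kappa\gl_1\gl_2+\gl_2^2\le\gl_0^2$. This is a sector of a conic, of area $\gl_0^2\Phi(\kappa)/2$, which proves the first claim. For $\kappa=-\kappa_0$ the point $(\gl_1,\gl_2)$ lies on the conic, and the ray through it cuts the sector in two. Linear changes of variables show that the two parts have areas $\gl_0\gl_i\Phi(\kappa_i)/2$, $i=1,2$. Hence $s_0=t_1+t_2$. If $\kappa_0\le0$, then $\gl_i\le\gl_0$. Otherwise the triangle is Euclidean and $\gl_i\le t_i\le s_0$.
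\end{proof}

For a piece $H$, define a measure on the $\gl$-lengths of its edges and legs by
\begin{equation}\label{wH}
dw_H:=\Bigl(\frac{\pi^2}6\Bigr)^{1-r(H)}\ind\{\gl\text{ is Delaunay}\}\prod_{\text{legs }h}2\gl_he^{-t_h}\prod\dl\gl .
\end{equation}
The constants in \eqref{WK} are
\begin{equation}\label{tau}
\tau_k:=\int dw_{C_k},\qquad k\ge2 .
\end{equation}
They are positive, since the vector $\gl\equiv1$ is Delaunay, and finite by Lemma~\ref{Lwild} below.

Call $x=(\gl,t):=(\gl_h,t_h)$ the \emph{state} of a leg $h$. By Lemma~\ref{Llens}, attaching a new vertex to $h$ multiplies \eqref{wH} by
\begin{equation}\label{kernel}
\frac2\gl\,e^{-(s-t)}\ind\{s>t\}\,d\gl_1d\gl_2,\qquad s:=s_{\bar h},
\end{equation}
and this is a probability measure. So $w_H$ extends to the graph obtained by attaching an infinite binary tree to each leg. For a single vertex, $\prod\dl\gl=\dl D\,d\alpha_1d\alpha_2$, and \eqref{wH} becomes
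\begin{equation}\label{onev}
\tfrac43\pi^2D^2e^{-\pi D}\sin\alpha_1\sin\alpha_2\sin\alpha_3\,dD\,d\alpha_1d\alpha_2,
\end{equation}
which has mass $1$. Hence the measures $w_H$, for trees $H$, are the marginals of an automorphism invariant probability measure $\mu$ on the infinite cubic tree. (One should think of $\mu$ as the Delaunay triangulation of a Poisson process of horoballs, dual to the ideal Poisson--Voronoi tessellation \cite{BCP,DCELU}. We do not use this.)

We need to sample \eqref{kernel} from noise that does not depend on $x$. Let
\[
\sigma(u):=\frac{\sin u}u,\qquad A(u):=\sin u-u\cos u,
\]
and let $\beta_{1,2}=(u\pm y)/2$ be the angles opposite to the two new legs. Then
\begin{equation}\label{step}
\sigma(u)=\frac\gl s,\qquad t_i=\frac{s\beta_i}u,\qquad\gl_i=\frac{s\sin\beta_i}u .
\end{equation}
For fixed $\gl$ we have $\dl\gl_1\,\dl\gl_2=\frac12du\,dy$. It follows that $(2/\gl)\,d\gl_1d\gl_2=\frac12ds\,dY$, where
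\begin{equation}\label{Y}
Y:=\frac{\sin y-y\cos u}{A(u)} .
\end{equation}
Thus $E:=s-t$ is standard exponential, $Y$ is uniform on $(-1,1)$, and the two are independent.

\subsection{Integrals over pieces}
A vertex is \emph{$\eta$-tame} if its three $\gl$-lengths lie in $[\eta,1/\eta]$, and its three angles and three gaps are at least $\eta$.

\begin{lemma}\label{Lwild}
There is a constant $C_0$ such that for every $\eps>0$, the following holds for some $\eta>0$. If $H$ is a loopless piece with at least one leg, and $F$ is a (possibly empty) set of vertices that carry legs, then
\[
w_H(\text{no vertex of $F$ is $\eta$-tame})\le C_0^{|H|}\eps^{|F|}.
\]
\end{lemma}

\begin{proof}
All norms are taken with respect to $\dl\gl$. Let $T(a,b,c)$ be the indicator of the triangle inequalities, and let
\[
\sk(a/b):=\int T(a,b,c)\,\dl c=\log\frac{a+b}{|a-b|}.
\]
Then $\sk\in L^1\cap L^2$ and $\|T(1,\cdot,\cdot)\|_2^2=\|\sk\|_1$. The operator $f\mapsto\int T(a,\cdot,\cdot)f(a)\,\dl a$, from one variable to two, has $L^2$ norm at most $\|\sk\|_2$, by the Cauchy--Schwarz inequality.

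We first claim that the integral of $\prod_vT$ over the $\gl$-lengths of $H$, modulo scaling, is at most $C^{|H|}$. This integral factorizes over the $2$-edge-connected components, each taken with its incident bridges and legs. A component with one vertex contributes $\|\sk\|_1$. In any other component, integrating out a bridge or leg turns $T$ into $\sk$. Such a component is $2$-connected. So its vertices can be ordered in such a way that the first and last are adjacent, and every other vertex has an earlier and a later neighbour \cite{LEC}. Fix $\gl=1$ on an edge joining the first and last vertices. The integral becomes a scalar product $\langle f,O_j\cdots O_1f'\rangle$. Here $f$ and $f'$ are $\sk$ or $T(1,\cdot,\cdot)$, and each $O_i$ acts on one or two variables, as convolution by $\sk$, as the operator above, or as its adjoint. This proves the claim. It also shows that we gain a small factor at every vertex where $\sk$ is replaced by a function with small $L^1$ and $L^2$ norms.

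Each leg factor in \eqref{wH} is at most $2\gl e^{-\gl}<1$, and the square root of one of them suffices to integrate over the scale. This settles the case $F=\emptyset$.

Now choose a leg at each vertex of $F$, and let $\eta\ll\eta'\ll1$. A vertex of $F$ that is not $\eta$-tame is of one of three kinds:
\begin{enumerate}
\item[(a)] its chosen leg has $\gl\notin[\eta',1/\eta']$;
\item[(b)] one of its angles, or a gap on one of its edges in $H$, is less than $\eta'$;
\item[(c)] it is of neither kind, but the gap on one of its legs is less than $\eta$.
\end{enumerate}
At the cost of a factor $3\cdot2^{|H|}$, we may fix a set of at least $|F|/3$ vertices of the same kind. For kind (a), the remaining square root of each leg factor is small. For kind (c), given the $\gl$-lengths on $H$, the events are independent, and each has small probability when $\eta$ is small in terms of $\eta'$.

For kind (b), keep a quarter of the vertices, pairwise nonadjacent, and integrate first over their chosen legs. At such a vertex, with chosen leg $c$ and other sides $a\ne b$, some angle is within $\eta'$ of $0$ or of a value determined by a neighbour. Each angle is a continuous function of $c\in[|a-b|,a+b]$ with finite level sets. So the integral over $c$ is at most $\sk'(a/b)$, where $\sk'\le\sk$ and $\sk'\to0$ pointwise as $\eta'\to0$. By dominated convergence, $\sk'$ is small in $L^1$ and $L^2$.
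\end{proof}

\subsection{Loss of information}
On the convex set of states $\{0<\gl<t\}$, we use the norm $|x|^2:=t^2+\gl^2/2$.

\begin{lemma}\label{Lcontr}
Let $(x_1,x_2)$ and $(x_1',x_2')$ be the states produced from $x$ and $x'$ by the same $(E,Y)$. Then
\[
\E\bigl(|x_1-x_1'|^2+|x_2-x_2'|^2\bigr)\le0.995\,|x-x'|^2 .
\]
\end{lemma}

\begin{proof}
By integration along a segment, it suffices to treat an infinitesimal variation $(\dot\gl,\dot t)$. Fix $E$, and hence $u$. Expectations are over $Y$, and by symmetry we take $Y$ uniform on $(0,1)$. Let $q:=y/u$, $p_i:=\beta_i/u=(1\pm q)/2$, $f_i:=A(\beta_i)/A(u)$ and $\sigma:=\sigma(u)$. Let $y'$ be the derivative of $y$ in $u$ for fixed $Y$. Differentiating \eqref{step} gives, with the upper sign for $i=1$,
\begin{equation}\label{var}
\dot t_i=p_i\dot t\pm b(\dot\gl-\sigma\dot t),\qquad
\dot\gl_i=\frac{\sin\beta_i}u\,\dot t+(f_i\pm b\cos\beta_i)(\dot\gl-\sigma\dot t),
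\end{equation}
where $b:=u(q-y')/(2A(u))$. The function
\[
\phi(u):=\frac{A(u)}{u^2\sin u}=\sum_{l\ge1}\frac2{\pi^2l^2-u^2}
\]
is increasing and convex, while $(\pi^2-u^2)\phi(u)$ is decreasing. Differentiating \eqref{Y} and applying Cauchy's mean value theorem, we get, for some $y_0\in(y,u)$,
\begin{equation}\label{yp}
\frac{y'}q=\frac1{\phi(u)}\cdot\frac{\sigma(y)-\sigma(u)}{\cos y-\cos u}=\frac{\phi(y_0)}{\phi(u)}\in\Bigl[1-\frac{u^2}{\pi^2},1\Bigr].
\end{equation}
Consequently,
\[
0\le b\le\frac{jq}2,\qquad j:=\frac{u^3}{\pi^2A(u)} .
\]
As $u$ grows, $j$ increases to $1$, because $A(u)/u^3=\int_0^1x^2\sigma(ux)\,dx$, and $\sigma j=1/(\pi^2\phi(u))$ decreases. Also $q$ decreases for fixed $Y$, because $y'\le q$. Its density is $\frac32(1-q^2)$ at $u=0$, and $1+\cos\pi q$ at $u=\pi$. In particular,
\[
m:=\E q^2=\frac13+\frac{2\sin u}{3A(u)}-\frac2{u^2}
\]
decreases from $1/5$.

Write $\dot\gl_i=c_i\dot t+d_i\dot\gl$, and $\|c\|^2:=\E(c_1^2+c_2^2)$, and similarly for other pairs. By \eqref{var}, $\dot t_1+\dot t_2=\dot t$ and $|\dot t_1-\dot t_2|\le q(|\dot t|+j|\dot\gl|)$. Hence
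\[
\E\bigl(|\dot x_1|^2+|\dot x_2|^2\bigr)\le\tfrac12\dot t^2+\tfrac12S\,(\dot t^2+\dot\gl^2),
\qquad S:=m(1+j^2)+\|c\|^2+\|d\|^2 .
\]
It suffices to prove that $S\le0.99$.

\emph{The bound on $c$.} We have $c_i=c_i^0\mp\sigma b\cos\beta_i$, where
\[
0\le c_i^0=p_i\sigma(\beta_i)\Bigl(1-p_i^2\frac{\phi(\beta_i)}{\phi(u)}\Bigr)\le p_i(1-p_i^2).
\]
Here we used $\phi(\beta)/\phi(u)\ge(\pi^2-u^2)/(\pi^2-\beta^2)$ and $\sigma(\beta)\le1-\beta^2/\pi^2$. The sum $\sum_ip_i^2(1-p_i^2)^2=(1-q^2)^2(9+q^2)/32$ decreases in $q$, so its mean is largest at $u=\pi$. This sum is at most $(9-17q^2+8q^4)/32$. At $u=\pi$ we have $\E q^2=\frac13-2\pi^{-2}$ and $\E q^4=\frac15-4\pi^{-2}+24\pi^{-4}$, so the mean is less than $2/9$. Therefore
\begin{equation}\label{cb}
\|c\|\le0.472+\sigma j\sqrt{m/2}.
\end{equation}

\emph{The bound on $f$.} For fixed $Y$, the derivative of $\log f_i$ in $u$ has the sign of $(1\pm y')/(1\pm q)-\phi(\beta_i)/\phi(u)$. For $i=2$ this is nonnegative because $y'\le q$. For $i=1$, \eqref{yp} gives
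\[
\phi(u)\frac{1+y'}{1+q}\ge\frac{\phi(u)+q\phi(y)}{1+q}\ge\frac{\phi(u)+\phi(y)}2\ge\phi(\beta_1).
\]
So $\|f\|^2$ is at most its value at $u=\pi$, which is
\[
\frac4{\pi^3}\int_0^\pi A(\beta)^2\sin^2\beta\,d\beta=\frac16+\frac{35}{16\pi^2}<0.389 .
\]
On $(0,2]$ we have $\phi<1/2$, so $A(u)/u^2$ increases there. For $u\le2$, this gives $f_i\le p_i^2$, and hence $\|f\|^2\le2/7$ by comparison with $u=0$.

\emph{The bound on $d$.} We have $f_1\ge p_1^3\ge p_1-\frac12\ge b$ and $\cos\beta_2\ge0$. Hence $0\le d_1\le f_1+b(\cos\beta_1)_+$ and $d_2^2\le f_2^2+b^2$. Also, $b(\cos\beta_1)_+\le\frac14jq(\pi-u-uq)_+\le j(\pi-u)^2/(16u)$. Therefore
\begin{equation}\label{db}
\|d\|\le\sqrt{\|f\|^2+mj^2/4}+j\min\Bigl(\frac{\sqrt m}2,\frac{(\pi-u)^2}{16u}\Bigr).
\end{equation}

On each interval below, we evaluate $m$, $\sigma j$ and $(\pi-u)^2/u$ at the left endpoint and $j$ at the right endpoint, and apply \eqref{cb} and \eqref{db}. Every entry is an upper bound.
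\[
\begin{array}{c|cccccc}
u&m&j&\sigma j&\|c\|&\|d\|&S\\\hline
(0,2]&0.200&0.466&0.304&0.569&0.649&0.989\\
{}[2,2.5]&0.182&0.609&0.212&0.536&0.662&0.976\\
{}[2.5,2.9]&0.167&0.809&0.146&0.515&0.654&0.970\\
{}[2.9,\pi)&0.148&1&0.067&0.491&0.654&0.965
\end{array}
\]
This proves the lemma.
\end{proof}

For finite measures, let $\mathsf H^2(P,P'):=\frac12\int(\sqrt{dP}-\sqrt{dP'})^2$ be the squared Hellinger distance. It decreases under Markov kernels. It is subadditive under sums of measures and under products of probability measures.

\begin{lemma}\label{Lrec}
There is $\rho<2^{-1/2}$ with the following property. Fix a directed edge of the infinite tree, and a set $V$ of edges at depth $R$ beyond it. Let $P_x$ be the law of the $\gl$-lengths in and beyond $V$, given that the first edge has state $x$. If $x,x'$ are independent states with the law given by $\mu$, then
\[
\E\,\mathsf H^2(P_x,P_{x'})\le C|V|\rho^{2R}.
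\]
\end{lemma}

\begin{proof}
Run the process from $x$ and from $x'$ with the same noise, and let $x_e,x'_e$ be the states of an edge $e$. By Lemma~\ref{Lcontr} and symmetry, $\E|x_e-x'_e|^2\le C\,0.4975^{\,l}$ at depth $l$. Let $\mathsf h_e\le1$ be the squared Hellinger distance between the laws of the observed variables beyond $e$, given the states $x_e$ and $x_e'$. It vanishes unless $e$ is on a path to $V$. By subadditivity, $\mathsf h_e$ is at most the conditional mean of the sum of $\mathsf h$ over the children $e_1,e_2$ of $e$.

Let $\omega_e:=(E_e,Y_e,E_{e_1},E_{e_2})$, and fix $\eta>0$. Call $e$ \emph{regular} if its head and the three neighbours of its head are $\eta$-tame in the first process. Then $x_e$ and $\omega_e$ lie in compact subsets $\mathcal K$ and $\mathcal K'$ of their open domains. Let $\chi$ be a smooth function of $\omega_e$ with compact support and values in $[0,1]$, equal to $1$ on $\mathcal K'$.

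The map $\omega_e\mapsto(\gl_{e_i},\,t_{e_i}+E_{e_i})_{i=1,2}$ is a diffeomorphism onto its image, and depends smoothly on $x_e$. So the image of the noise law weighted by $\chi^2$ has a density whose square root is a smooth $L^2$-valued function of $x_e$. If $e$ has depth at most $R-2$, the observed variables beyond $e$ are obtained from these four numbers by a fixed Markov kernel. When $x_e\in\mathcal K$, split the noise law into its parts weighted by $\chi^2$ and by $1-\chi^2$. This gives
\[
\mathsf h_e\le C_\eta|x_e-x_e'|^2+\E\Bigl[\bigl(1-\chi(\omega_e)^2\ind\{x_e\in\mathcal K\}\bigr)\sum_{f}\mathsf h_f\Bigm|x_e,x_e'\Bigr],
\]
where $f$ runs over the grandchildren of $e$. The factor before the sum vanishes if $e$ is regular.

Use subadditivity down to depth $R_0:=\lfloor0.999R\rfloor$, and then iterate the last inequality. Along each path to $V$, the last term survives only if every second edge from depth $R_0$ on is irregular. In that case at least $(R-R_0)/4-1$ vertices on the path or next to it are not tame. Apply Lemma~\ref{Lwild} to the path, and to the path with its neighbours. If $\eta$ is small enough, this event has probability at most $C3^{-R}$. Hence the mean in the statement is at most $C|V|(0.4975^{R_0}+3^{-R})$. Finally, $0.4975^{0.999}<1/2$.
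\end{proof}

Given the $\gl$-lengths in a ball, the subtrees outside it are independent and depend only on their initial states. Taking for $V$ a whole level, and then a single edge, we obtain the following.

\begin{corollary}\label{Ctail}
Let $f$ be a bounded local function, and let $\mathcal F_R$ be generated by the variables outside the ball of radius $R$. Then $\mu(f\mid\mathcal F_R)\to\mu(f)$ in $L^1(\mu)$ as $R\to\infty$. Bounded local functions of a fixed range, placed at distance $k$, have covariance $O(\rho^k)$. Both statements remain true if independent variables are attached to the vertices and edges.\qed
\end{corollary}

\section{Polygons in surfaces}\label{Spoly}

A \emph{$k$-gon} in $\bS_g^*$ is an isometric immersion of an ideal $k$-gon with a marked side, which is injective on the interior and sends the vertices to the cusp. Its sides may coincide in pairs. Its \emph{shape} is given by the $2k-3$ $\gl$-lengths of a triangulation. A \emph{test function} is a bounded function $f\ge0$ of the shape such that the $\gl$-lengths of some fixed triangulation are bounded above on its support, and
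\[
I(f):=\frac{\pi^2}6\int f\prod_{\text{sides}}2\gl\ \prod\dl\gl<\infty .
\]
By Ptolemy's relation, $\prod\dl\gl$ does not depend on the triangulation. Let $I_g(f):=\frac1{3n}\E\sum_Pf(P)$, summed over the $k$-gons with distinct sides.

\begin{lemma}\label{Lint}
Let $f_0$ be a test function. Then $I_g(f)\to I(f)$, uniformly over $0\le f\le f_0$. The expected sum of $f_0$ over the $k$-gons with coinciding sides is $o(n)$.
\end{lemma}

\begin{proof}
Consider a component of the complement of $P$ that is not a disc. Each of its boundaries is a closed chain of sides, homotopic to a closed geodesic, and the region between the two is a \emph{crown}. (Volumes of surfaces with crowns are studied in \cite{GS}.) An annulus consists of two crowns. Any other such component consists of crowns and a compact \emph{core}. Let $\Sigma$ be the union of $P$, the discs and the crowns, cut along these geodesics. It is a surface with one cusp and geodesic boundary.

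We unfold in Fenchel--Nielsen coordinates, as in Mirzakhani's integration formula \cite{Mir07}. The polygons of a given topological type contribute
\begin{equation}\label{unfold}
\frac1{V_{g,1}}\int f\prod_{\text{cores}}\Bigl(V_{g_i,m_i}(\ell)\prod\ell\Bigr)\prod_{\text{annuli}}\ell\,\delta(\ell-\ell')\ d\WP_\Sigma\prod d\ell
\end{equation}
to $\E\sum_Pf(P)$, up to a bounded factor if some core is a one-holed torus.

\emph{Coordinates.} Triangulate $P$ and the discs. Triangulate each crown by one spiralling arc from each spike. The triangle on its $i$-th side has two corners at the cusp, with horocyclic lengths of the form $b_i/\gl_i$ and $1/(b_i\gl_i)$. Adding up the shears gives $\prod_ib_i=e^{\ell/2}$, for a suitable orientation. The spikes have horocyclic lengths $\omega_i=b_{i-1}/\gl_{i-1}+1/(b_i\gl_i)$. The Jacobian matrix is cyclic bidiagonal, and we find
\begin{equation}\label{crown}
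2\sinh(\ell/2)\prod_i\dl b_i=\prod_i\gl_i\,d\omega_i .
\end{equation}
The $\gl_i$ and $\omega_i$ determine the crown. For given $\gl_i$, all sufficiently large $\omega_i$ occur, because the equations for the $b_i$ can then be solved by contraction.

Every arc has an end at the cusp, and its shear is the difference of the logarithmic lengths of the two corners next to that end. So $\log\gl$ and $\log b$ are linear coordinates for the shears and the scale, and (F2) gives
\begin{equation}\label{shear}
d\WP_\Sigma\prod d\ell\ \dl\Omega=c\prod\dl\gl\prod\dl b,
\end{equation}
where $c$ depends only on the triangulation of $\Sigma$.

Call $P$ \emph{free} if its sides are distinct and its complement is connected. We claim that then $c=4^{k-1}$. In this case $|\chi(\Sigma)|=k-1$. All logarithmic corner lengths are integers if and only if one of them and all shears are integers. The linear equation that the cusp imposes on the shears has a coefficient $\pm1$. So the lattice of these points has covolume $2^{k-1}$ for the left side of \eqref{shear}. In the other coordinates, it is defined by three conditions: $\log(b_i/\gl_i)\in\mathbb Z$; $2\log\gl\in\mathbb Z$ on the $2k-3$ arcs of $P$; and these integers have an even sum in each of the $k-2$ triangles. Its covolume there is $2^{k-2}/2^{2k-3}$. This proves the claim.

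On the support of $f_0$, all coordinates $\log\gl$ and $\log b$ are $O(\log g)$, and hence so are the lengths $\ell$. Indeed, every corner has length at most $\Omega$. This gives $\gl\ge1/\Omega$ and $|\log b_i|\le\log(\gl_i\Omega)$, and it bounds the diagonals of the discs one after another.

\emph{Free polygons.} There are $(k-1)!$ types, given by the cyclic order of the corners of $P$ around the cusp. Each has one core, and $V_{g_1,m_1}/V_{g,1}\sim(8\pi^2g)^{1-k}\sim(2\Omega)^{1-k}$ by (F3) and \eqref{Omega}. By (F3), \eqref{crown} and \eqref{shear}, the expression \eqref{unfold} equals
\[
\frac{(1+o(1))4^{k-1}}{(2\Omega)^{k-1}}\int f\prod_{\text{sides}}\gl\prod\dl\gl
\int\Omega\,\delta\Bigl(\omega(P)+\sum_{i=1}^k\omega_i-\Omega\Bigr)\prod_id\omega_i,
\]
where $\omega(P)$ is the horocyclic length inside $P$. The inner integral is at most $\Omega^k/(k-1)!$, and is asymptotic to this for each fixed shape. Sum over the types and divide by $3n$. Since $2^{k-1}\Omega/(3n)=2^k\pi^2/6$, dominated convergence gives $I(f)+o(1)$, uniformly in $f$.

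\emph{Other polygons.} Suppose that $j$ pairs of sides coincide, and that there are $d$ discs, $a$ annuli and $l\ge1$ cores. The numbers $|\chi|$ of the cores add up to $2g-k+j+d$. By (F3), the sum of $\prod V_{g_i,m_i}/V_{g,1}$ over their possible genera is $O(g^{-(k-1-j-d)-(l-1)})$. At most $k-2j-3d-2a$ spikes are next to a core, and each contributes $O(g)$, by (F3) and \eqref{crown}. The remaining variables contribute a power of $\log g$. The total is $O(g^{2-j-2d-2a-l}\log^Cg)$, which is $o(n)$ unless $P$ is free.
\end{proof}

\begin{proposition}\label{Plocal}
For every $R$, the ball of radius $R$ around the root of $\bK_g^*$ is a tree whp, and the law of its $\gl$-lengths converges in total variation to the marginal of $\mu$.
\end{proposition}

\begin{proof}
Let $P$ be a polygon with distinct sides. Almost surely, its complement has a unique triangulation whose inner arcs are all Delaunay. For existence, minimize $\sum\gl_1\gl_2\gl_3$, summed over the triangles. Only finitely many arcs have bounded $\gl$-length, and flipping an arc with $\kappa_h+\kappa_{\bar h}<0$ decreases the sum, by Ptolemy's relation. Uniqueness is the convexity argument of \cite{Pen87}. Lift a component of the complement to a convex cone in Minkowski space, and consider the function that is linear on each triangle and equals $1$ at the light-like vectors of the horocycles. By \eqref{del}, it is concave and bends along every inner arc. So it is the least concave homogeneous function with these values, and it determines the triangulation.

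Let $s_i$ be the value $s_h$ of the triangle across side $i$ of $P$. Let the \emph{thresholds} $t_1,\dots,t_k\ge0$ be bounded functions of the shape, with sum $|t|$. Call $P$ \emph{clear} if $s_i>t_i$ for all $i$. We claim that for every $j\ge0$ and every test function $f_0$,
\begin{equation}\label{bonf}
\limsup_g\sup_{0\le f\le f_0}\bigl|I_g(f\ind_{\mathrm{clear}})-I(fe^{-|t|})\bigr|\le I\bigl(f_0|t|^j/j!\bigr).
\end{equation}

For $j=0$ this follows from Lemma~\ref{Lint}. Assume it for $j$, for all $k$ and all thresholds. If $P$ is not clear, let $i$ be the first index with $s_i\le t_i$, and add the triangle across side $i$ to form a $(k+1)$-gon $P'$. On $P'$, keep the thresholds of the sides before $i$, and put those of the sides after $i$ equal to $0$. On the two new sides, use the values $t_h$ of the new triangle.

Suppose that $P'$ has distinct sides. By the uniqueness above, it arises in this way if and only if it is clear and its new triangle has $s\le t_i$. The other $P'$ are negligible by Lemma~\ref{Lint}. So, with $f_i(P'):=f(P)\ind\{s\le t_i\}$,
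\[
I_g(f\ind_{\mathrm{clear}})=I_g(f)-\sum_iI_g(f_i\ind_{\mathrm{clear}})+o(1).
\]
By Lemma~\ref{Llens}, each $f_i$ is a test function, the new thresholds have sum $|t'|=t_1+\dots+t_{i-1}+s$, and for any function $F\ge0$,
\[
\sum_iI\bigl(f_iF(|t'|)\bigr)=I\Bigl(f\int_0^{|t|}F(x)\,dx\Bigr).
\]
Taking $F(x)=e^{-x}$ and $F(x)=x^j/j!$ gives \eqref{bonf} for $j+1$.

Let $j\to\infty$, so that the left side of \eqref{bonf} vanishes. Now triangulate $P$ according to a tree $H$. Let $f_0$ be the indicator of a compact set of Delaunay vectors, and take as thresholds the values $t_h$ on the legs. Then $P$ is clear exactly when its triangles belong to the Delaunay triangulation of $\bS_g^*$, and $I(fe^{-|t|})=\int f\,dw_H$. Since $w_H$ has mass $1$, the result follows.
\end{proof}

We next show that two surfaces with the same cut locus look independent. For a local function $f$, let $f_h$ be its value at the half-edge $h$, or $0$ if the relevant ball is not a tree.

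\begin{lemma}\label{Ltwo}
Let $\gl$ be the vector of $\gl$-lengths on $\bK_g^*$, and let $\tilde\gl$ be a conditionally independent copy of it given $\bK_g^*$. For bounded local functions $f,\tilde f$,
\[
\frac1{3n}\sum_hf_h(\gl)\tilde f_h(\tilde\gl)\pto\mu(f)\mu(\tilde f).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{Plocal} and approximation in $L^1(\mu)$, we may assume that $f$ is continuous. We may then multiply $\gl$ by an independent factor $\zeta$, with $\log\zeta$ uniform on $[-n^{-1/2},n^{-1/2}]$. The resulting law is $\prod\dl\gl$ on the union of the cones, restricted to $|\log(\Omega/\pi^2n)|\le n^{-1/2}$ and normalized.

Choose two uniform half-edges $h,h'$. Resample the $\gl$-lengths in the balls of radius $R$ around them, independently, from their conditional laws under $\mu$ given the outside. When slightly larger balls are disjoint trees, which holds whp, this preserves the unrestricted measure $\prod\dl\gl$ on the cone. By Proposition~\ref{Plocal}, it changes $\Omega$ by a tight amount. So whp the restriction still holds, and the resampling changes our law by $o(1)$ in total variation. Consequently,
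\[
\Bigl|\E\bigl[(f_h-\mu(f))(f_{h'}-\mu(f))\tilde f_h\tilde f_{h'}\bigr]\Bigr|\le C\,\bigl\|\mu(f\mid\mathcal F_R)-\mu(f)\bigr\|_{L^1(\mu)}+o(1).
\]
By Corollary~\ref{Ctail}, the average of $(f_h-\mu(f))\tilde f_h$ tends to $0$ in $L^2$. The case $\tilde f=1$, applied to $\tilde\gl$, gives the limit of the average of $\tilde f_h$.
\end{proof}

\section{Colourings of cubic graphs}\label{Scol}

\subsection{Colours}
We now describe the system by finitely many colours, without any approximation. The construction is related to Nummelin's splitting of Markov chains \cite{Num}.

Given a Delaunay vector $\gl$, choose independently for each edge a number $\theta_h$ with the arcsine law on $(\alpha_h,\pi-\alpha_{\bar h})$, and let $\theta_{\bar h}:=\pi-\theta_h$. The density of these numbers, times the Delaunay indicator, is a product over the vertices of
\[
\psi:=\prod_{i=1}^3\bigl(\pi(\theta_i-\alpha_i)\bigr)^{-1/2}.
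\]
Here $\psi$ is a function of the three pairs $(\gl_i,\theta_i)$ at the vertex, and is $0$ unless the triangle exists and all $\theta_i>\alpha_i$.

Partition $(0,\infty)\times(0,\pi)$ into finitely many rectangular \emph{boxes}, symmetrically under $\theta\mapsto\pi-\theta$, so that $\{\gl\le1\}$ is a union of boxes. Let $\psi_0$ be the infimum of $\psi$ over each product of three boxes. Declare each vertex \emph{good} with probability $\psi_0/\psi$, independently. Thus a good vertex carries the factor $\psi_0$, which sees only the boxes. Orient each edge by a fair coin, and \emph{erase} it with a small positive probability.

The colour $\xi_h$ of a half-edge is $*$ if its edge is erased or has no good end. Otherwise $\xi_h$ records the box of $(\gl_h,\theta_h)$, which ends are good, and the orientation, all as seen from $h$. Let $\cA$ be the set of colours $a\ne*$ whose probability $\mu(a)$ is positive; the others have no weight on any graph. Reversing an edge gives an involution $a\mapsto\bar a$ of $\cA$ without fixed points. On a half-edge with a colour in $\cA$, $\gl$ lies in a fixed compact subset of $(0,\infty)$.

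Let $w(H,\xi)$ be the $w_H$-measure of the event that the half-edges of $H$ get the colours $\xi$. We set $w(H,\xi):=0$ if a loop has colour $*$, or if $H$ has no legs and all its edges have colour $*$. We extend $w$ multiplicatively to disconnected graphs. Then $\sum_\xi w(C_k,\xi)=\tau_k$ for $k\ge2$, and we define $\tau_1$ by the same formula.

\begin{lemma}\label{Lcol}
\textup{(i)} Cutting an edge of colour $a\in\cA$ into two legs multiplies $w(H,\xi)$ by $\mu(a)$.

\textup{(ii)} There is a constant $C_1$ such that for every $\eps>0$, the boxes and the erasure probability can be chosen with the following property. For $H$ and $F$ as in Lemma~\ref{Lwild}, the colourings in which every vertex of $F$ has a half-edge of colour $*$ have total weight at most $C_1^{|H|}\eps^{|F|}$. This remains true if $\gl$ is multiplied by $\zeta\in[1/2,2]$ before colouring.
\end{lemma}

\begin{proof}
(i) Say that the vertex of $h$ is good. After the cut, $h$ and $\bar h$ carry separate variables $x$ and $x'$, each in a prescribed box. The integral over the rest of $H$ is a function $F(x')$ of $x'$ alone. Each new leg leads to an outer tree, whose first vertex has the status prescribed by the colour. Let $m(x)$ and $m'$ be the integrals over these trees. The second is constant, because its first vertex is good. Apart from the factors $\pi^2/6$ and the coin probabilities, which match, the cut graph has weight $m'\int m\int F$, the uncut graph has weight $\int F$, and $\mu(a)=m'\int m$.

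(ii) Take $\eta$ from Lemma~\ref{Lwild}. At an $\eta/2$-tame vertex, the three pairs $(\gl_i,\theta_i)$ lie with conditional probability close to $1$ in a compact set near which $\psi$ is positive and continuous. If the boxes are fine enough and erasures are rare enough, such a vertex is good and has no erased edge with conditional probability at least $1-\eps$. These events are independent for pairwise nonadjacent vertices. Now either half of the vertices of $F$ are not $\eta$-tame, or an eighth of them are $\eta$-tame and pairwise nonadjacent. This gives the bound with $\eps^{1/8}$ in place of $\eps$.
\end{proof}

\subsection{More notation}
We treat one colouring ($i=1$) and a pair of colourings of the same graph ($i=2$) together. The weight of a pair is the product of the weights. Let $\mu_1:=\mu$ and $\mu_2:=\mu\otimes\mu$. An edge is \emph{regenerating} if its colour belongs to $\cA^i$. Cutting all regenerating edges leaves loopless coloured pieces, called \emph{blocks}. By Lemma~\ref{Lcol}(i), the two sides of a regenerating edge are independent under $\mu_i$, given its colour.

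For a coloured graph $H$ with legs, let $\chi(H)$ be its number of vertices minus its number of edges, and let
\[
\Lambda(H):=(3n)^{\chi(H)}2^{|H|}w(H)/|\Aut H| .
\]
We fix the boxes so that $\eps$ in Lemma~\ref{Lcol} is small enough. In particular, $\mu(*)$ is small. Then, for some constant $M$, the blocks satisfy
\begin{equation}\label{sparse}
\sum_{|B|=s,\ r(B)=r}\Lambda(B)\le Ce^{-3s}(Ms/n)^{r-1}.
\end{equation}
To see this, count pairings of half-edges: the sum of $1/|\Aut|$ over the uncoloured pieces with these parameters is at most $C^ss^{r-1}$, with $C$ absolute. At least $(s+2-2r)/3$ vertices carry legs. If $s\ge2$, half of them have a half-edge of colour $*$ in the same colouring. So the blocks on a given piece with legs have total weight at most $(4C_1^2)^s\eps^{(s-2r)/6}$. If there are no legs, then $r>s/2$. In that case we cut one edge in each colouring, and absorb all constants into $M^r$.

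Lemma~\ref{Lcol}(ii), applied to long paths, also shows that blocks are almost surely finite in the infinite tree, and in the trees attached to any piece. For a tree block $B$, the root vertex therefore lies in a copy of $B$ with $\mu_i$-probability $|B|\Lambda(B)/n$.

The \emph{charge} of an edge is a vector with $p_i:=1+i|\cA|/2$ coordinates. The first is $2/3$. The others are the indicators that the edge has colour $\{a,\bar a\}$, for each such pair and each of the $i$ colourings. We add further \emph{leg coordinates}, indexed by $\cA^i$. In a block, let $\bc(e)$ be the charge of $e$ if $e$ is an edge. If $e$ is a leg, let $\bc(e)$ be half its charge plus the unit vector of its colour in the leg coordinates. Put $\bv(B):=\sum_e\bc(e)$, whose first coordinate is $|B|$.

Let $d(e,e')$ be the number of vertices between $e$ and $e'$, and define
\[
\Gamma_i(z):=\frac1{3n}\sum_{\text{tree blocks }B}\Lambda(B)\sum_{e,e'}z^{d(e,e')}\bc(e)\bc(e')^{\mathsf T},
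\qquad\sQ_i(z):=\Gamma_i(z)-\iota\Delta_i\iota^{\mathsf T}.
\]
Here $\Delta_i$ is diagonal with entries $\mu_i(a)$, indexed by the pairs $\{a,\bar a\}\subset\cA^i$, and $\iota$ sends such a pair to the sum of its two leg unit vectors. For $i=1$, the edges of a block have colour $*$, so the colour coordinates of $\bc$ are determined by the leg coordinates. Let $\Gamma_1'$ be $\Gamma_1$ without these redundant coordinates. A change of variables of determinant $\pm1$ gives
\begin{equation}\label{Q1}
|\det\sQ_1(z)|=\det\Delta_1\,|\det\Gamma_1'(z)| .
\end{equation}

Let $\tau^*_{i,k}$ be the weight of the colourings of $C_k$ with no regenerating edge on the cycle, and put
\[
c_i(z):=\sum_k\frac{(2z)^k}{2k}\tau_{i,k}^*,\qquad
F_i(z):=e^{-2c_i(z)}\frac{\det\sQ_i(z)}{(\det\Delta_i)^2}.
\]
Thus $c_i(1)=\sum_{r(B)=1}\Lambda(B)$. These functions do not depend on $n$, and by \eqref{sparse} they are analytic for $|z|<2$.

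\subsection{Lemmas and proof of Theorem~\ref{T2}}

\begin{lemma}\label{Llat}
The vectors $\bv(B)$ of the tree blocks of positive weight, without the redundant coordinates if $i=1$, generate a lattice of covolume $2$. Apart from integrality of the counts, its only constraint is that the numbers of legs and vertices have the same parity.
\end{lemma}

\begin{proof}
For $i=2$, change coordinates so that the colour coordinates count only the edges of $B$, and not its legs. This preserves volume. Consider a character of the integer lattice that is trivial on every $\bv(B)$. Erasing an edge in one colouring keeps a weight positive. So the character is trivial on the colour coordinates.

Let $a,b\in\cA^i$. Condition $\mu_i$ on a half-edge having colour $a$, or colour $b$, and look at the colours at depth at least $R$ on its side. By Corollary~\ref{Ctail}, for large $R$ the two laws are not mutually singular. Stop at the first regenerating edges at depth at least $R$, and erase all edges in between. We get two blocks of positive weight that differ only in the colour of one leg. So the character takes the same value $\omega$ on all leg unit vectors.

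There are blocks with one vertex and with two. If $\omega_0$ is the value on the first unit vector, then $\omega_0\omega^3=\omega_0^2\omega^4=1$. Hence $\omega_0=\omega=\pm1$.
\end{proof}

\begin{lemma}\label{Ldet}
We have $\tau_k=1+O(\rho_1^k)$ for some $\rho_1<2^{-1/2}$. Moreover, for $z\in[0,1]$,
\begin{equation}\label{detid}
|F_2(z)|=\frac{9\,F_1(z)^2}{2(1+2z)}\exp\Bigl(-\sum_{k\ge1}\frac{(2z)^k}k(\tau_k-1)^2\Bigr)\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Along a fixed ray of the infinite tree, let $\xi_0,\xi_1,\dots$ be the colours of the half-edges by which it enters its vertices. Let $T\ge1$ be the first regeneration time, and put
\[
R_i(z)_{ab}:=\mu_i\bigl((2z)^T\ind\{\xi_T=b\}\mid\xi_0=a\bigr),\qquad a,b\in\cA^i .
\]
Let $J$ be the permutation matrix of $a\mapsto\bar a$. There are $2^d$ ways to continue a ray through $d$ vertices. So the submatrix of $\sQ_i(z)$ on the leg coordinates is $\diag(\mu_i)(R_i(z)-I)J$. Decomposing a coloured cycle at its regenerating edges, we get for small $z$
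\begin{equation}\label{trace}
e^{-2c_i(z)}\det(I-R_i(z))=\exp\Bigl(-\sum_k\frac{(2z)^k}k(\tau_k)^i\Bigr).
\end{equation}

The entries of $(I-R_1(z))^{-1}$ are $\sum_k(2z)^k\mu(\xi_k=b\mid\xi_0=a)$. By Corollary~\ref{Ctail}, this matrix is a rank one matrix divided by $1-2z$, plus a matrix analytic for $|z|<1/(2\rho)$. We may assume $\rho>1/2$. So $(1-2z)/\det(I-R_1(z))$ is analytic in that disc. Its reciprocal is analytic too, since $R_1(1/2)$ is stochastic. Hence it has an analytic logarithm, and \eqref{trace} gives the estimate for $\tau_k$.

Let $\Sigma_i(z)$ be the Schur complement of the leg submatrix in $\sQ_i(z)$. For small $z$, expand the inverse of this submatrix as a geometric series. The terms correspond to chains of adjacent blocks, and the two half charges on a regenerating edge recombine. The result is
\[
\Sigma_i(z)=\frac12\sum_{e'}z^{d(e,e')}\mu_i\bigl(\mathrm{charge}(e)\,\mathrm{charge}(e')^{\mathsf T}\bigr),
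\]
where $e$ is a fixed edge and $e'$ runs over all edges of the tree. Centre the colour coordinates by subtracting multiples of the first coordinate. The matrix becomes block diagonal, because the two colourings are independent. Hence $\det\Sigma_i=s(z)\,\Sigma(z)^i$, where $\Sigma(z)$ does not depend on $i$, and
\[
s(z)=\frac29\sum_{e'}z^{d(e,e')}=\frac29\cdot\frac{1+2z}{1-2z}.
\]
Now $F_i$ is $\pm\det\Sigma_i$ times \eqref{trace}, and $\tau_k^2-2\tau_k=(\tau_k-1)^2-1$. This gives the identity in \eqref{detid} for small $z$, and then on $[0,1]$ by analytic continuation.

Finally, $\Gamma_1'(z)$ is positive definite. For $0\le z<1$, the reason is that $z^{d}$ is a strictly positive definite kernel on a tree and the vectors $\bc(e)$ span. For $z=1$ it follows from Lemma~\ref{Llat}. So $F_1(z)\ne0$ by \eqref{Q1}.
\end{proof}

Fix a small $\delta_0\le1/(2M)$. For a colouring $\xi$ of a cubic graph with $n$ vertices, let $N(\xi)$ be the vector of the numbers of half-edges of each colour in $\cA$. Define $N(\xi,\tilde\xi)$, indexed by $\cA^2$, in the same way. Call $\xi$ \emph{admissible} if its blocks that are not trees cover at most $\delta_0n$ vertices. Call a pair admissible if the same holds for its blocks, and moreover $\|N(\xi,\tilde\xi)/3n-\mu_2\|_1\le\delta_0$.

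Let $Z_N(G)$ be the total weight of the admissible $\xi$ with $N(\xi)=N$. Let $Z_{N,\tilde N}(G)$ be that of the admissible pairs with $N(\xi)=N$ and $N(\tilde\xi)=\tilde N$. Without an argument, these are evaluated at $\bG_n$. Let $\P_N$ be the law of $(G,\xi)$ proportional to $\P(\bG_n=G)\,w(G,\xi)$, restricted to the colourings counted by $Z_N$. In the next two statements, $N$ and $\tilde N$ are any integer vectors, invariant under $a\mapsto\bar a$, with $N/3n\to\mu$ and $\tilde N/3n\to\mu$.

\begin{lemma}\label{Lmom}
\textup{(i)} If $\tilde N-N$ is bounded, then $\E Z_{\tilde N}\sim\E Z_N$.

\textup{(ii)} Under $\P_N$, the coloured graph seen from a uniform half-edge converges locally to $\mu$, and the $X_k$ converge to independent $\Po(\nu_k^0\tau_k)$ variables.

\textup{(iii)} $\E Z_{N,\tilde N}\sim\E Z_N\,\E Z_{\tilde N}\,\exp\sum_k\nu_k^0(\tau_k-1)^2$.
\end{lemma}

\textit{Idea of the proof:} A coloured graph is a multiset of blocks together with a matching of their legs. This turns both moments into point probabilities of compound Poisson vectors. The second moment is then a Gaussian sum, and Lemma~\ref{Ldet} gives both its convergence and its value.

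\begin{proof}
A multiset with $k_B$ copies of each block $B$, having $n$ vertices and leg counts $N$, gives
\[
\frac{n!\,6^n\prod_{\{a,\bar a\}}N_a!}{\prod_Bk_B!\,|\Aut B|^{k_B}}
\]
coloured configurations. By Lemma~\ref{Lcol}(i), each has weight $\prod_Bw(B)^{k_B}\prod_{\{a,\bar a\}}\mu(a)^{-N_a}$. Let $\mathbf V:=\sum k_B\bv(B)$, summed over the tree blocks, with independent $k_B\sim\Po(\Lambda(B))$. In the size and leg coordinates, $\E\mathbf V=(n,3n\mu)$. A tree has two more legs than vertices, so
\begin{equation}\label{tot}
\sum_{\text{tree blocks}}\Lambda(B)=\tfrac12\bigl(3n\mu(\cA)-n\bigr).
\end{equation}
Dividing by $(3n-1)!!$ and using Stirling's formula, we obtain
\begin{equation}\label{EZ}
\E Z_N\sim\sqrt{\pi n}\ \frac{\sum_{\cC}\Lambda(\cC)\,\P\bigl(\mathbf V+\bv(\cC)=(n,N)\bigr)}{\prod_{\{a,\bar a\}}\P\bigl(\Po(3n\mu(a))=N_a\bigr)} .
\end{equation}
Here $\cC$ runs over the disjoint unions of blocks that are not trees, with at most $\delta_0n$ vertices in all.

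The vector $\mathbf V$ is a sum of $3n$ independent copies of a fixed vector with exponential moments. Let $\mathcal I_1$ be its rate function, let $x:=N/3n$, and let $\gamma:=\nabla\mathcal I_1(1/3,x)$. Tilt by $\gamma$, and apply the local limit theorem on the lattice of Lemma~\ref{Llat}. This theorem is uniform for small tilts. For fixed $\cC$, the probability in the numerator of \eqref{EZ} is asymptotic to
\[
2(6\pi n)^{-(1+|\cA|)/2}(\det\Gamma_1'(1))^{-1/2}e^{-3n\mathcal I_1(1/3,x)} .
\]
For all $\cC$, it is at most $Ce^{|\cC|}$ times this. By \eqref{sparse} and dominated convergence, the sum over $\cC$ produces the factor $e^{c_1(1)}$. Using \eqref{Q1}, we get
\begin{equation}\label{EZ1}
\E Z_N\sim2\sqrt{\pi n}\,(6\pi n)^{-p_1/2}|F_1(1)|^{-1/2}e^{3n\Psi(x)},
\end{equation}
where
\[
\Psi(x):=\sum_{\{a,\bar a\}}\Bigl(x_a\log\frac{x_a}{\mu(a)}-x_a+\mu(a)\Bigr)-\mathcal I_1(1/3,x).
\]
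Since $\nabla\Psi(\mu)=0$, (i) follows.

Let $H$ be a coloured graph whose legs have colours in $\cA$. Treat a marked copy of $H$ as one more block in \eqref{EZ}. We find that the expected number of copies of $H$ under $\P_N$ is $(1+o(1))\Lambda(H)$ for fixed $H$. It is at most $Ce^{|H|}\Lambda(H)$, uniformly over all $H$ with a bounded number of regenerating edges. Taking trees $H$ gives the local convergence.

For a mixed factorial moment of the $X_k$, let $H$ be the union of the chosen cycles and of the blocks that they meet. By \eqref{sparse}, we can pass to the limit term by term. The terms with $\chi(H)<0$ vanish in the limit. In the other terms, each cycle lies in its own unicyclic component, and the sum of $\Lambda$ over the possible components of a $k$-cycle is $\nu_k^0\tau_k$. This proves (ii).

For (iii), formula \eqref{EZ} holds for the pairs with $N(\xi,\tilde\xi)=3ny$, where now all coordinates of $\mathbf V$ are prescribed. Let $\tilde x:=\tilde N/3n$. The exponent becomes
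\[
\Psi_2(y):=\sum_{\{a,\bar a\}\subset\cA^2}\Bigl(y_a\log\frac{y_a}{\mu_2(a)}-y_a+\mu_2(a)\Bigr)-\mathcal I_2(1/3,x,\tilde x,y).
\]
The upper bounds above are uniform for $\|y-\mu_2\|_1\le\delta_0$, if $\delta_0$ is small. It remains to sum over $y$.

\emph{Concavity.} At $x=\tilde x=\mu$ and $y=\mu_2$, the Hessian of $\Psi_2$ is $\Delta_2^{-1}-\iota^{\mathsf T}\Gamma_2(1)^{-1}\iota$. By the inertia formula for Schur complements, it has as many negative eigenvalues as $\sQ_2(1)$. By \eqref{detid}, $\sQ_2(z)$ is nonsingular on $[0,1]$, so this number is the same for $\sQ_2(0)$. The leg submatrix of $\sQ_2(0)$ is $-\diag(\mu_2)J$, which is negative definite on the range of $\iota$. So the Hessian is negative definite. For small $\delta_0$ and large $n$, $\Psi_2$ is therefore uniformly strictly concave in our range.

\emph{The maximum.} Write $\gamma=(\gamma_0,(\gamma_a))$. Glue tree blocks with the weights $w(B)e^{\gamma\cdot\bv(B)}$, dividing by $x_a$ at each regenerating edge of colour $a$. By the choice of $\gamma$, this defines an invariant colouring $\mu'$ of the infinite tree with $\mu'(a)=x_a$. Define $\tilde\mu'$ from $\tilde x$ in the same way.

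The blocks of $\mu'\otimes\tilde\mu'$ are finite. Indeed, the union $H$ of the blocks of one colouring that meet a given path of length $k$ satisfies $\mu(e^{|H|})\le C^k$. Since $\gamma\to0$, H\"older's inequality gives $\mu'(\mathcal E)\le2^k\mu(\mathcal E)^{1/2}$ for events $\mathcal E$ concerning the colours along the path, and Lemma~\ref{Lcol}(ii) applies.

Put $\gamma'_a:=\gamma_a+\gamma_{\bar a}-\log(x_a/\mu(a))$. On a tree block $B$ of a pair, with colour coordinates $o_a$ for the first colouring,
\[
\log\frac{\mu'(\xi)}{\mu(\xi)}=\gamma_0|B|+\sum_{\{a,\bar a\}}\gamma'_ao_a+\sum_{\text{legs }h}\bigl(\gamma_{\xi_h}-\tfrac12\gamma'_{\xi_h}\bigr).
\]
This is linear in $\bv(B)$. So the block intensities of $\mu'\otimes\tilde\mu'$ are an exponential tilt of $\Lambda$. Under this tilt, $\mathbf V/3n$ has mean $(1/3,x,\tilde x,x\otimes\tilde x)$, and hence the tilt is $\nabla\mathcal I_2$ at that point. Its leg coordinates $(a,b)$ and $(\bar a,\bar b)$ add up to $\log\bigl(x_a\tilde x_b/(\mu(a)\mu(b))\bigr)$. Therefore $y=x\otimes\tilde x$ is the critical point of $\Psi_2$. Applying \eqref{tot} to the original and to the tilted intensities, we find
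\[
\Psi(x)=-\frac{\gamma_0}3-\sum_{\{a,\bar a\}}\gamma'_ax_a,
\qquad\text{and likewise}\qquad\Psi_2(x\otimes\tilde x)=\Psi(x)+\Psi(\tilde x).
\]

\emph{The Gaussian sum.} The determinant of the Hessian is $\det\sQ_2(1)/(\det\Gamma_2(1)\det\Delta_2)$. So Laplace's method gives
\[
\E Z_{N,\tilde N}\sim2\sqrt{\pi n}\,(6\pi n)^{-p_2/2}|F_2(1)|^{-1/2}e^{3n(\Psi(x)+\Psi(\tilde x))}.
\]
Since $2p_1-p_2=1$, \eqref{EZ1} shows that the ratio in (iii) tends to $\sqrt{3/2}\,|F_1(1)|\,|F_2(1)|^{-1/2}$. By \eqref{detid}, this is $\exp\sum_k\nu_k^0(\tau_k-1)^2$.
\end{proof}

\begin{proposition}\label{PZ}
We have $\lim_K\limsup_n\E\bigl|Z_N/\E Z_N-W_K^0[\tau]\bigr|=0$.
\end{proposition}

\begin{proof}
Let $(G,\xi)$ have the law $\P_N$, and let $\tilde\xi$ be a conditionally independent copy of $\xi$ given $G$. We show first that for local functions $f,\tilde f$ of the colours, with values in $[0,1]$,
\begin{equation}\label{overlap}
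\frac1{3n}\sum_h\bigl(f_h(\xi)-\mu(f)\bigr)\tilde f_h(\tilde\xi)\pto0 .
\end{equation}

Fix $\eta>0$. By Corollary~\ref{Ctail}, there is $R$ such that the conditional mean $f^R$ of $f$, given the colours outside the ball of radius $R$, is within $\eta$ of $\mu(f)$ in $L^1(\mu)$. Choose $m$ uniform half-edges. The average over them differs from the one in \eqref{overlap} by $O(m^{-1/2})$ in $L^2$. By Lemma~\ref{Lmom}(ii), whp their $R$-balls lie in disjoint subtrees bounded by regenerating edges outside the balls.

On this event, fix $G$, $\tilde\xi$, the $m$ half-edges, and $\xi$ outside the balls. By Lemma~\ref{Lcol}(i), the weights of the possible completions of $\xi$ are proportional to a product of conditional laws under $\mu$. By Hoeffding's inequality, the completions for which the average of $(f_h-f^R_h)\tilde f_h$ over the $m$ half-edges exceeds $\eta$ in absolute value carry a fraction at most $2e^{-m\eta^2/2}$ of the weight. All completions are admissible, and have $\|N(\xi)-N\|_1\le C_Rm$. So this deviation has probability at most
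\[
o(1)+2e^{-m\eta^2/2}\sum_{\|N'-N\|_1\le C_Rm}\frac{\E Z_{N'}}{\E Z_N}.
\]
By Lemma~\ref{Lmom}(i), the sum is asymptotically at most polynomial in $m$. Letting $m\to\infty$ and then $\eta\to0$ proves \eqref{overlap}.

Thus the empirical local law of $(\xi,\tilde\xi)$ converges to $\mu_2$, whose blocks are finite. So the pair is admissible whp, which means that $Z_{N,N}/Z_N^2\to1$ in $\P_N$-probability. Choose $\eta_n\to0$ so slowly that the event $\mathcal G:=\{Z_{N,N}\ge(1-\eta_n)Z_N^2\}$ has $\P_N$-probability tending to $1$. By Lemma~\ref{Lmom}, $L:=Z_N\ind_{\mathcal G}/\E Z_N$ satisfies the assumptions of Lemma~\ref{LSSC}. It differs from $Z_N/\E Z_N$ by $o(1)$ in $L^1$.
\end{proof}

The bound obtained for each $K$ does not depend on the sequence $N$. So Proposition~\ref{PZ}, like Lemma~\ref{Lmom}, holds uniformly for $\|N/3n-\mu\|_1\le\delta_n$, whenever $\delta_n\to0$.

\begin{proof}[Proof of Theorem~\ref{T2}]
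For a small $\delta<\delta_0/3$, put
\[
\varphi(x):=\bigl(1-\|x-\mu\|_1/\delta\bigr)_+,\qquad Z:=\sum_N\varphi(N/3n)Z_N,
\]
and let $Z^{(2)}\le Z^2$ be the corresponding double sum of the $Z_{N,\tilde N}$. Let $\gl$ be the vector of $\gl$-lengths on $\bK_g^*$, and let $\xi^\zeta$ be a colouring built from $\zeta\gl$. By (F1), for $G\in\cU_g$,
\begin{equation}\label{Zvol}
Z(G)=c_g\vol(G)\,\E\bigl(\mathsf T\mid\bK_g^*=G\bigr),
\end{equation}
where $c_g$ depends only on $g$, and
\[
\mathsf T:=\int_0^\infty\E\Bigl(\varphi\bigl(N(\xi^\zeta)/3n\bigr)\ind\{\xi^\zeta\text{ is admissible}\}\Bigm|\bK_g^*,\gl\Bigr)\frac{d\zeta}\zeta .
\]

If the integrand is positive, then $\zeta\gl$ lies in a fixed compact set on more than half of the edges. Any two such $\zeta$ have a bounded ratio, so $\mathsf T\le C$. Moreover, the proportion of edges with $\zeta\gl\le1$ is then within $\mu(*)+2\delta$ of $\mu(\gl\le1)$. By Lemma~\ref{Ltwo} and monotonicity, whp this excludes all $\zeta\notin[1/2,2]$.

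For $\zeta\in[1/2,2]$, Lemma~\ref{Ltwo} shows that the empirical local law of $\xi^\zeta$ converges to the corresponding colouring $\mu^\zeta$ of the tree. By Lemma~\ref{Lcol}(ii), its blocks are finite. Hence
\[
\mathsf T\pto\int_{1/2}^2\varphi(\mu^\zeta)\,\frac{d\zeta}\zeta>0 .
\]
With \eqref{Zvol}, this gives
\begin{equation}\label{A}
\E\Bigl|\frac{Z(\bU_g)}{\E Z(\bU_g)}-\frac{\vol(\bU_g)}{\E\vol(\bU_g)}\Bigr|\to0 .
\end{equation}
Lemma~\ref{Ltwo} also shows that the pair of colourings built from $\zeta\gl$ and $\tilde\zeta\tilde\gl$ has the local limit $\mu^\zeta\otimes\mu^{\tilde\zeta}$, whose blocks are finite too. So with probability tending to $1$, either one of the two factors $\varphi$ vanishes or the pair is admissible. Therefore
\begin{equation}\label{B}
Z^{(2)}(\bK_g^*)/Z(\bK_g^*)^2\pto1 .
\end{equation}
Both \eqref{A} and \eqref{B} remain true if $\delta=\delta_n\to0$ slowly enough. We make this choice.

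Return to $\bG_n$, and let $L:=Z/\E Z$ and $L':=L\ind\{Z^{(2)}\ge Z^2/2\}$. By Lemma~\ref{Lmom}(iii), $L'$ is bounded in $L^2$. Since $\bar U^2$ is uniformly integrable (Proposition~\ref{PU}), so is $\bar UL'$. By \eqref{A} and \eqref{B}, $\E(\bar UL')\sim\E(\bar UL)$. Hence $\bar UL$ is uniformly integrable too. Also, $\limsup_n\E W_K^0[\tau]^2$ is bounded in $K$. Proposition~\ref{PZ} now gives
\[
\lim_K\limsup_n\E\bigl(\bar U\,|L-W_K^0[\tau]|\bigr)=0 .
\]

On loopless graphs, $W_K^0[\tau]=W_K\exp\bigl(-\sum_{k\le K}(\tau_k-1)/k\bigr)$. By Lemma~\ref{Ldet}, the last factor has a positive limit as $K\to\infty$. Moreover, $\E W_K(\bU_g)\to1$ for each $K$. So \eqref{t2} holds with $Z$ in place of $\vol$, and \eqref{A} completes its proof. The limit law follows from Section~\ref{Sgraph} and Lemma~\ref{Ldet}.
\end{proof}

\section{Closed surfaces}\label{Sclosed}

By Theorem~\ref{T2}, the density of $\bK_g^*$ with respect to $\bU_g$ is uniformly integrable and has a positive limit. So Theorem~\ref{T1} holds for $\bK_g^*$. It remains to prove the following.

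\begin{proposition}
The total variation distance between $\bK_g$ and $\bK_g^*$ tends to $0$.
\end{proposition}

\begin{proof}
Let $o$ be a point of a closed surface. Its cut locus is dual to the Delaunay triangulation with the single vertex $o$. For an edge of length $\ell$, put $\gl:=\sinh(\ell/2)$. A hyperbolic triangle has a circumscribed circle exactly when these numbers satisfy the triangle inequalities, and the hyperbolic Delaunay condition is \eqref{del}; see \cite{NP,GGLSW}. So the pointed surfaces with cut locus $G$ correspond to the Delaunay vectors $\gl$ on $G$ with $\Theta(\gl)=2\pi$. Here $\Theta:=\sum_v\vartheta_v$, and $\vartheta_v$ is the angle sum of the hyperbolic triangle $v$.

Let $p_1,p_2,p_3$ be the vertices of such a triangle on the hyperboloid, and let $S:=\gl_1^2+\gl_2^2+\gl_3^2$. The Gram determinant and the formula for the area give
\begin{equation}\label{trig}
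|\det(p_1,p_2,p_3)|=4\gl_1\gl_2\gl_3\sqrt{1+D^{-2}},\qquad
\tan\frac\vartheta2=\frac{4+2S}{|\det(p_1,p_2,p_3)|}.
\end{equation}
Let a prime denote the derivative in $\log\zeta$ under the scaling $\gl\mapsto\zeta\gl$. Since $S\le3D^2$,
\begin{equation}\label{der}
-\vartheta'=\Bigl(1+\frac4{2+S}-\frac1{1+D^2}\Bigr)\sin\vartheta\ge\sin\vartheta .
\end{equation}
So $\Theta$ decreases from $n\pi$ to $0$ along each ray, and the ray contains exactly one closed surface. This identifies pointed closed surfaces with cusped surfaces having the same cut locus. We now compare the two measures.

Let $\gamma_e\in\mathrm{PSL}_2(\mathbb R)$ be the holonomies of the edges, for a frame at $o$. By Witten's formula for the symplectic volume \cite[\S4]{Wit} (see \cite[\S3]{SW} for this group) and Goldman's theorem \cite{Gol}, the Weil--Petersson measure times the Liouville measure of the frame is
\[
\prod_ed\gamma_e\prod_v\delta(\text{product of the }\gamma_e^{\pm1}\text{ around the triangle }v),
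\]
up to a constant depending only on $g$. Here $d\gamma_e$ is Haar measure.

In polar coordinates, $d\gamma_e$ is $\sinh\ell_e\,d\ell_e=4\gl_e^2\,\dl\gl_e$ times the uniform measure on the directions of the two ends of $e$. These directions amount to one rotation of the frame and $3n$ corner angles with sum $2\pi$. Varying a corner angle multiplies the product around its triangle by a rotation about the corresponding vertex. So integrating the three angles of $v$ against its delta function gives a constant divided by $|\det(p_1,p_2,p_3)|$. By \eqref{trig}, we are left with
\[
\prod_v(1+D_v^{-2})^{-1/2}\,\delta(\Theta-2\pi)\prod_e\dl\gl_e .
\]
Hence the law of the pointed closed surface has a density $c_g\mathsf J$ with respect to that of $\bS_g^*$, where $c_g$ is a constant and
\[
\mathsf J:=\frac{2\pi}{|\Theta'|}\prod_v(1+D_v^{-2})^{-1/2}
\]
is evaluated at the scale where $\Theta=2\pi$.

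We claim that $\mathsf J(\bS_g^*)\pto1$. Let $\omega_v:=S/(\gl_1\gl_2\gl_3)$ be the horocyclic length in the triangle $v$ of $\bS_g^*$. By \eqref{onev}, its mean under $\mu$ is
\[
4\int_0^\pi(\pi-\alpha)\sin^2\alpha\,d\alpha=\pi^2 .
\]
By \eqref{Omega}, this is also its average over $\bK_g^*$. So Proposition~\ref{Plocal} implies that $\omega_v$ is uniformly integrable for a uniform $v$, and hence $\max_v\omega_v/n\pto0$. Every side of $v$ has $\gl\ge2/\omega_v$. Thus, after scaling by any $\zeta$ of order $n$, all $\gl$ and $D$ tend to infinity uniformly, and
\[
\sum_vD_v^{-2}\le\zeta^{-2}\sum_v\omega_v^2\pto0 .
\]
By \eqref{trig} and \eqref{der}, $\vartheta_v\sim-\vartheta_v'\sim\omega_v/\zeta$, uniformly in $v$. So $\Theta=2\pi$ at $\zeta\sim\pi n/2$, and there $|\Theta'|\to2\pi$. This proves the claim, and Fatou's lemma gives $\limsup c_g\le1$.

Conversely, the injectivity radius of $\bS_g$ at a uniform point tends to infinity in probability \cite{Mir13,Monk}. So whp all $\gl$ of the closed surface are large. Then all $\vartheta_v$ are small by \eqref{trig}, and $\mathsf J\le1+o(1)$ by \eqref{der}. The set where this holds has probability at most $c_g(1+o(1))$ for the closed surface, so $\liminf c_g\ge1$. Thus $c_g\mathsf J\pto1$, and Scheff\'e's lemma completes the proof.
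\end{proof}

This proves Theorem~\ref{T1}, and with it Corollary~\ref{C1} and the remaining part of Theorem~\ref{T3}.

\end{document}
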